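\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Hyp}[Thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rk}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Obs}[Thm]{Observation}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\IA}{\mathbb{A}}
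\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Weighted resolution of surfaces in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, singularities can be resolved by repeating one step: a weighted blow-up of the locus where a local invariant is maximal. The invariant used there fails in positive characteristic, already for surfaces. We construct an upper semicontinuous, functorial invariant whose maximum drops after every weighted blow-up, for reduced surfaces in excellent regular schemes of any dimension and for ideals on excellent regular threefolds. There is no assumption on the characteristic or on the residue fields.
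\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $W$ be an excellent regular scheme and let $X\subset W$ be a reduced closed subscheme of pure codimension. For varieties in characteristic zero, Abramovich, Temkin and W{\l}odarczyk \cite{ATW} and McQuillan \cite{McQ} attach to $X\subset W$ an upper semicontinuous, functorial invariant with values in a well-ordered set. Its maximal locus is regular and carries a weighted center, and one stack-theoretic blow-up of this center lowers the maximum. Hence $X$ is resolved by repeating a single step, with no record of the earlier steps. An invariant with these properties is called \emph{wonderful} in \cite[\S 3.1.1]{AT}.

In positive characteristic the construction breaks down for surfaces. The following example is due to W{\l}odarczyk \cite{Wl}. For $y^2+u_1^2u_2=0$ over a perfect field of characteristic two, the invariant of \cite{ATW} is $(2,2)$ at the generic point of the singular line and $(2,3,3)$ at each of its closed points. So it is not upper semicontinuous. Moreover, the weighted blow-up prescribed at the origin reproduces the equation. Abramovich and Temkin \cite[\S 2.2]{AT} state the problem of redefining the invariant, and they point out that an algorithm of this type might not exist in positive characteristic. Apart from special classes of singularities, such as those in \cite{Wl}, the only case known to us is that of plane curves over a field, settled by Abramovich, Quek and Schober \cite{AQS1}, \cite{AQS2}.

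The existence of resolutions of surfaces is of course classical \cite{Ab}, \cite{Li}, \cite{CJS}, and so is principalization in dimension three \cite{Ab}, \cite{CP08}. But Lipman's process \cite{Li} involves normalization and is not embedded, while the process of Cossart, Jannsen and Saito \cite{CJS} depends on its own history. The invariant of Cossart and Schober \cite{CS20}, which decreases along the latter process, also uses the history and is not upper semicontinuous. For recent work on resolution in large characteristic, see \cite{PS}.

Our aim is to \emph{construct a wonderful invariant for surfaces}, in any characteristic (including mixed characteristic) and in any embedding dimension.

\smallskip

Weighted blow-ups lead out of the category of schemes, so we need some terminology. A \emph{stack} $\cW$ is a Noetherian algebraic stack with a smooth cover $U\to\cW$ by an excellent scheme. A \emph{local ring of $\cW$ at $\xi\in|\cW|$} is a ring $\cO_{U,x}$, where $x$ is a generic point of the fiber of such a cover over $\xi$. We say that $\cW$ has \emph{dimension at most $d$} if all these rings have. For schemes this is the usual notion. Weighted centers and their blow-ups are recalled in section~\ref{sec:centers}. The set
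\[
\Gamma:=\{(n,\delta)\in\IZ_{\geq0}\times\IQ_{\geq0}\mid n!\,\delta\in\IZ\}
\]
is well-ordered for the lexicographic order.

\begin{MainThm}\label{Main:A}
Let $\cW$ be a regular stack and let $\cX\subset\cW$ be a non-empty reduced closed substack of pure codimension $r\geq1$ and of dimension at most two. One can attach to $\cX\subset\cW$ a function $\iota_\cX\colon|\cX|\to\Gamma$ and a weighted center $\cF_\cX$ on $\cW$ with the following properties.
\begin{enumerate}
\item The function $\iota_\cX$ is upper semicontinuous. Its first entry is the multiplicity, and it equals $(1,0)$ exactly at the regular points.
\item The support of $\cF_\cX$ is the maximal locus of $\iota_\cX$. In particular, this locus is regular.
\item The blow-up $\cW'$ of $\cF_\cX$ and the strict transform $\cX'$ satisfy the same hypotheses, unless $\cX'$ is empty, and
\[
\iota_{\cX'}(\xi')<\max\iota_\cX\qquad\text{for every }\xi'\in|\cX'|.
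\]
\item Let $\phi\colon\cW_1\to\cW$ be a regular morphism such that $\cX_1:=\phi^{-1}(\cX)$ is non-empty and has dimension at most two. Then $\iota_{\cX_1}=\iota_\cX\circ\phi$. If $\phi$ is surjective, then $\cF_{\cX_1}$ is the pull-back of $\cF_\cX$.
\end{enumerate}
Consequently, finitely many repetitions of this step make $\cX$ regular, without changing its regular locus.
\end{MainThm}

\begin{MainThm}\label{Main:B}
Let $\cW$ be a regular stack of dimension at most three and let $\cI\subsetneq\cO_\cW$ be an ideal which is non-zero on every component. One can attach to $\cI$ an upper semicontinuous function $\iota_\cI\colon|\cW|\to\Gamma$, whose first entry is the order of $\cI$, and a weighted center supported on its maximal locus. The blow-up of this center has dimension at most three, and the weak transform $\cI'$ satisfies
\[
\max\iota_{\cI'}<\max\iota_\cI.
\]
The function and the center are compatible with regular morphisms between such stacks, as in Theorem~\ref{Main:A}(4). After finitely many repetitions the weak transform is the unit ideal, and the pull-back of $\cI$ is invertible.
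\end{MainThm}

As in \cite{ATW}, the outcome is a stack, and we do not assert that the exceptional divisors have normal crossings.

\smallskip

Let us describe the invariant. Let $R$ be a local ring of $\cW$ and let $(A,\fm)$ be the corresponding local ring of $\cX$, of multiplicity $n$. The \emph{slope} $\delta(A)$ is the supremum of the rational numbers $\epsilon\geq1$ such that $r$ members of some regular system of parameters of $R$ become integral over $\fm^\epsilon$ in $A$. For hypersurfaces this is the number $\delta$ of Hironaka's characteristic polyhedron \cite{Hi}. For a minimal embedding it is the Samuel slope of Benito, Bravo and Encinas \cite{BBE}.

We call the point \emph{ordinary} if there is a permissible weighted center, of codimension at most one in $\cX$, whose normal cone has multiplicity less than $n$ outside the vertex (Definition~\ref{Def:final}). Otherwise the point is \emph{special}. We put
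\[
\iota:=(n,0)\ \text{ at ordinary points},\qquad \iota:=(n,\delta(A))\ \text{ at special points}.
\]
All points of W{\l}odarczyk's surface are ordinary. The two theorems rest on two local facts. First, at a special point there is a unique permissible center with lexicographically smallest weights, and it is supported at the point (Theorem~\ref{Thm:special}). Second, its blow-up lowers the pair $(n,\delta)$ (Theorem~\ref{Thm:drop}). The analogue of the second fact is false for threefolds, in every positive characteristic (Example~\ref{Ex:dim3}). We leave open whether some other invariant works in higher dimension.

Several ideas in the proof are borrowed. Evaluating the invariant at generic points of torus orbits, where the residue field is imperfect, is taken from \cite{AQS2}. Section~\ref{sec:extremal} is a weighted variant of Hironaka's vertex preparation \cite{Hi}. This process may be infinite, and avoiding the completion is the subject of \cite{CP15} and \cite{CS21}. From the proof of \cite[Proposition~4.1]{CS21} we take the argument that a formal center descends when it is the whole maximal stratum. Finite projections are used to study the multiplicity as in \cite{Vi}, and the differentiation in Lemma~\ref{Lem:roots} is of the kind found in \cite{Mo}.

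\smallskip

Here is the plan of the paper. In section~\ref{sec:centers} we introduce permissible weighted centers. In section~\ref{sec:extremal} we minimize their weights and prove uniqueness. Ordinary points are treated in section~\ref{sec:ordinary} and special points in section~\ref{sec:special}. Theorems~\ref{Main:A} and~\ref{Main:B} are deduced in sections~\ref{sec:globalI} and~\ref{sec:globalII}. The last section contains examples.

\section{Permissible Weighted Centers}\label{sec:centers}

Let $(R,M,k)$ be a regular local ring. A regular system of parameters $(x)=(x_1,\ldots,x_N)$ and a non-zero vector $a\in\IQ^N_{\geq0}$ define ideals
\[
\cF^\lambda:=\langle x^B\mid a\cdot B\geq\lambda\rangle,\qquad\lambda\in\IQ_{\geq0},
\]
and a valuation $v(g):=\sup\{\lambda\mid g\in\cF^\lambda\}$. We call $v$, or the family $\cF$, a \emph{(weighted) center} with \emph{presentation} $(x;a)$. Its \emph{support} is defined by $\fp:=\langle x_i\mid a_i>0\rangle$. The graded ring is
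\[
\gr_v(R)=(R/\fp)[X_i\mid a_i>0],\qquad X_i:=\ini_v(x_i),\quad\deg X_i=a_i.
\]
In particular, $\cF^\lambda$ is $\fp$-primary for $\lambda>0$. Every non-zero $g\in R$ is a finite sum $\sum c_Bx^B$ with units $c_B$ and distinct exponents \cite[Proposition~2.1]{CP19}, and then $v(g)=\min a\cdot B$ for all $a$.

\begin{Lem}\label{Lem:present}
Let $v$ be a center with weights $a$.
\begin{enumerate}
\item A regular system of parameters $(x')$ with $v(x_i')\geq a_i$ for all $i$ presents $v$. Any lift of a minimal system of homogeneous generators of the $R/\fp$-algebra $\gr_v(R)$ is part of a presentation of $v$.
\item Let $R_0\to R$ be a regular local homomorphism of regular local rings. If each $\cF^\lambda$ is extended from an ideal $\cF_0^\lambda\subset R_0$, then $\cF_0$ is a center, with the same positive weights.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The ideals defined by $(x';a)$ are contained in the $\cF^\lambda$. They are $\fp$-primary and have the same colengths in $R_\fp$, so they are equal to them. Lifts of homogeneous generators generate $\fp$ modulo every $\cF^\lambda$. As $\cF^\lambda\subset\fp^2$ for large $\lambda$, they generate $\fp$, and the first assertion applies.

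(2) By faithful flatness $\cF_0$ is a multiplicative filtration, and its graded ring $G$ satisfies $G\otimes_{R_0}R=\gr_v(R)$. Lift to $R_0$ a minimal system of homogeneous generators of the $R_0$-module $G_+/G_+^2$. By (1), these elements are part of a presentation of $v$. Hence they are part of a regular system of parameters of $R_0$, and by faithful flatness they define $\cF_0$.
\end{proof}

We recall weighted blow-ups from \cite{ATW}, \cite{QR}, \cite{Wl}. Let $\ell>0$ be such that the $\ell a_i$ are coprime integers. Set
\[
B:=\Spec\,R[s,x_i'\mid a_i>0]/\langle x_i-s^{\ell a_i}x_i'\rangle,\qquad B_+:=B\setminus V(x_i'\mid a_i>0).
\]
The scheme $B$ is the spectrum of the extended Rees algebra of $v$. It is regular, it carries an action of $\Gm$, and its divisor $s=0$ is $\Spec\gr_v(R)$. The \emph{blow-up} of $v$ is $[B_+/\Gm]$. It is proper over $\Spec R$ and an isomorphism outside $V(\fp)$. A \emph{center on a regular stack} is a family of ideals which, locally on a smooth cover, is trivial or given by coordinates and weights as above. The local blow-ups then glue.

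\begin{Hyp}\label{Hyp}
Until the end of section~\ref{sec:special}, $(R,M,k)$ is an excellent regular local ring with infinite residue field, and $A=R/J$, where all minimal primes of $J$ have height $r\geq1$ and $d:=\dim A\leq2$. We write $\fm$ for the maximal ideal of $A$ and $n:=e(A)$ for its multiplicity. The ring $A$ need not be reduced.
\end{Hyp}

Let $\cV(A)$ be the set of discrete real valuations, centered at $\fm$, of the function fields of the irreducible components of $\Spec A$. We view them as functions on $R$. The following facts are standard.
\begin{enumerate}
\item[(F1)] An element $g$ is integral over an ideal $\fa\subset A$ if and only if $\nu(g)\geq\nu(\fa)$ for all $\nu\in\cV(A)$ \cite[Theorem~6.8.3]{SH}.
\item[(F2)] (Rees) An $\fm$-primary ideal of multiplicity $n$ is a reduction of $\fm$ \cite[Theorem~11.3.1]{SH}.
\item[(F3)] On a closed subscheme of pure codimension of an excellent regular scheme, the multiplicity is upper semicontinuous, and it is preserved by regular base change. If the subscheme is reduced, its points of multiplicity one are its regular points. See \cite{Be} and \cite[\S40]{Na}.
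\end{enumerate}

For a center $v$, let $\gr_v(A):=\gr_v(R)/\langle\ini_v(g)\mid g\in J\rangle$, and let $C:=\Spec\gr_v(A)$ be the \emph{cone} of $v$. Its \emph{vertex} is the zero locus of the elements of positive degree. The strict transform $B_A\subset B$ is the schematic closure of $\Spec A\times\Gm$. Thus $s$ is not a zero divisor on $B_A$, and it cuts out $C$.

\begin{Def}\label{Def:perm}
Let $(y;u)=(y_1,\ldots,y_r;u_1,\ldots,u_d)$ be a regular system of parameters and let $w\in([0,1]\cap\IQ)^d$. Let $v$ be the center giving weight $1$ to each $y_i$ and weight $w_j$ to $u_j$. We say that $(y;u;w)$ is \emph{permissible} if $\gr_v(A)$ is finite over
\[
S:=(R/\fp)[U_j\mid w_j>0].
\]
A center is \emph{permissible of type $w$} if it has such a presentation. We write $w>0$ if all $w_j$ are positive.
\end{Def}

\begin{Rk}\label{Rk:perm}
By the graded Nakayama lemma, finiteness means that $\gr_v(A)/\langle M,U\rangle$ has finite length. Let $v$ be a center with weights in $[0,1]$, of which $r+c\geq r$ are equal to $1$. Then $v$ is permissible if and only if the quotient of $\gr_v(A)$ by $M$ and the variables of degree less than $1$ has dimension at most $c$. In this case, every presentation becomes permissible after a general linear change of the coordinates of weight $1$. No change is needed if $c=0$.

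It follows that permissibility of a center ascends and descends along regular local homomorphisms. It also follows that the $M$-adic valuation is permissible of type $(1,\ldots,1)$.
\end{Rk}

\begin{Lem}\label{Lem:val}
The triple $(y;u;w)$ is permissible if and only if
\begin{equation}\label{eq:P}
\nu(y_i)\geq\min_j\frac{\nu(u_j)}{w_j}\qquad\text{for all $i$ and all }\nu\in\cV(A),
\end{equation}
where a term with $w_j=0$, and an empty minimum, count as $\infty$. In particular, for fixed $(y;u)$, permissibility is preserved by increasing $w$ and by passing to rational limits in $w$.
\end{Lem}

\begin{proof}
By (F1), condition \eqref{eq:P} says that $y_i^N$ is integral over $\langle u_j^{N/w_j}\mid w_j>0\rangle A$, for sufficiently divisible $N$. The initial form of an equation of integral dependence shows that $Y_i$ is integral over $S$.

Conversely, let $(y;u;w)$ be permissible and suppose that \eqref{eq:P} fails for $\nu$. After rescaling and renumbering, $\nu(y_1)=\min_i\nu(y_i)=1$ and $\nu(u_j)>w_j$ for all $j$. A monic homogeneous equation for $Y_1$ over $S$ lifts to $y_1^m+g+g'\in J$, where $g$ is a combination of monomials of weight $m$ which involve some $u_j$, and $v(g')>m$. Then $\nu(g)>m$ and $\nu(g')>m$. So an element of $J$ has the finite value $m$, which is absurd.
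\end{proof}

\begin{Lem}\label{Lem:mult}
Let $(y;u;w)$ be permissible.
\begin{enumerate}
\item We have $J\subset\fp$ and $e(A_\fp)=n$. Every component of $C$ dominates $\Spec S$, and $\gr_v(A)$ has rank $n$ over $S$.
\item For every prime $\fq\subset S$,
\begin{equation}\label{eq:proj}
n=\sum_{Q\in C,\ Q\cap S=\fq}[\kappa(Q):\kappa(\fq)]\cdot e(\fq\,\cO_{C,Q}).
\end{equation}
\item For $Q\in C$ we have $e(\cO_{B_A,Q})\leq e(\cO_{C,Q})\leq n$. If $e(\cO_{C,Q})=n$, then $Q$ is the only point over $\fq:=Q\cap S$, $\kappa(Q)=\kappa(\fq)$, and $e(\fq\,\cO_{C,Q})=n$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $(u_+)$ consist of the $u_j$ of positive weight, and let $c$ be their number. By \eqref{eq:P}, $\langle u_+\rangle A$ is a reduction of $\fp A$, and $\langle u\rangle A$ is a reduction of $\fm$. So $\dim A/\fp A\geq d-c=\dim R/\fp$, whence $J\subset\fp$. The other $u_j$ form a regular system of parameters of $R/\fp$. The associativity formula for parameter ideals therefore gives
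\[
n=e(\langle u\rangle A)=e(\langle u_+\rangle A_\fp)=e(A_\fp).
\]
For sufficiently divisible $N$, the elements $u_j^{N/w_j}$ generate a reduction of $\cF^NA$, and $\cF^{Nm}=(\cF^N)^m$ for all $m$. Hence the length of $A_\fp/\cF^\lambda A_\fp$ is asymptotic to $n\lambda^c/(c!\prod_{w_j>0}w_j)$. Comparing with $S_\fp$, we find that the rank is $n$.

As $C$ is a Cartier divisor in $B_A$, it has pure codimension $r$ in $\Spec S[Y]$. Since it is finite over $S$, all its components dominate $\Spec S$. This proves (1).

The ring $S_\fq$ is regular, so the multiplicity of the $S_\fq$-module $\gr_v(A)_\fq$ is its rank. This is \eqref{eq:proj}. Part (3) follows, because $e(\cO_{C,Q})\leq e(\fq\,\cO_{C,Q})$, and because dividing by a non-zero divisor does not lower the multiplicity.
\end{proof}

\begin{Lem}\label{Lem:trivial}
Let $(y;u;w)$ be permissible with $w>0$. The following are equivalent:
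\begin{enumerate}
\item $C_\red$ is regular at the vertex;
\item $C_\red\to\Spec S$ is birational;
\item there are $H_i\in S$, homogeneous of degree $1$, such that all $Y_i-H_i$ vanish on $C_\red$.
\end{enumerate}
In this case we say that the cone is \emph{trivial}.
\end{Lem}

\begin{proof}
If (1) holds, the ring of $C_\red$ is a polynomial ring in $d$ of the variables $Y_i,U_j$. Its rank over $S$ is $\prod w_j$ divided by the product of their degrees, hence at most $1$. This gives (2). Next, (2) implies (3) since $S$ is normal, and (3) clearly implies (1).
\end{proof}

The cone tells us whether the weights can be lowered.

\begin{Lem}\label{Lem:perturb}
Let $(y;u;w)$ be permissible with $w>0$, and let $w'\in([0,1]\cap\IQ)^d$.
\begin{enumerate}
\item Suppose that for each $i$ there is a monic homogeneous $F_i\in S[Y_i]$ vanishing on $C_\red$, all of whose monomials have weight at least $\deg F_i$ for the weights $(1;w')$. Then $(y;u;(1-\varepsilon)w+\varepsilon w')$ is permissible for all small rational $\varepsilon>0$.
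\item Suppose that $w'_j\leq w_j$ for all $j$ and that $(y;u;w')$ is permissible. Then, on the cone $C$ of type $w$, each $Y_i$ is integral over $k[U_j\mid w_j'=w_j]$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) After replacing $F_i$ by a power, we have $F_i=\ini_v(f_i)$ with $f_i\in J$. Then $f_i$ is the sum of a lift of $F_i$ and of a finite combination of monomials of weight greater than $\deg F_i$. The latter inequalities survive a small change of the weights. So the new initial form of $f_i$ is again a monic polynomial in $Y_i$ over $k[U]$.

(2) Take the initial form, for the weights $w$, of an equation of integral dependence of $y_i^N$ over $\langle u_j^{N/w_j'}\mid w_j'>0\rangle A$.
\end{proof}

\begin{Lem}\label{Lem:threshold}
Let $d\geq1$. Let $w(t)$ be one of the families
\[
\text{\rm(a)}\ \ (t,\ldots,t),\ \ 0\leq t\leq1,\qquad\quad\text{\rm(b)}\ \ (w_1,t),\ \ 0\leq t\leq w_1,
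\]
where in {\rm(b)} $d=2$ and $w_1>0$ is fixed. Suppose that $(y;u;w(t))$ is permissible for some rational $t$. Then there is a least such $t$, say $t_0$. If $t_0>0$, there are integers $1\leq l\leq n$, $j\geq1$ and $i\geq0$ with $jt_0=l$ in case {\rm(a)}, and $iw_1+jt_0=l$ in case {\rm(b)}.
\end{Lem}

\begin{proof}
Fix a sufficiently divisible $N$. Put $\fa:=0$ in case (a) and $\fa:=u_1^{N/w_1}A$ in case (b), and let $\fb:=\fa+\langle y_1^N,\ldots,y_r^N\rangle A$. Since $\langle u\rangle A$ is a reduction of $\fm$, condition \eqref{eq:P} reads
\[
\nu(\fb)<\nu(\fa)\ \Longrightarrow\ t\,\nu(\fb)\geq N\nu(\fm).
\]
This is vacuous on a component of $\Spec A$ on which $\fb$ vanishes. On any other component, take the normalized blow-up of $\fb\fm$, and let $Z$ be the set of points of the closed fiber at which $\fa\cO\neq\fb\cO$. By normality, the condition says that $t\dv(\fb)-N\dv(\fm)$ is effective near $Z$. These are finitely many non-strict linear inequalities with rational coefficients. So $t_0$ exists.

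Suppose $t_0>0$. The minimal polynomials of the $Y_i$ on the components of $C$ are homogeneous, have coefficients in $S$, and have degree at most $n$. If there were no relation as in the statement, they would involve no $U_j$ in case (a), and would not involve $U_2$ in case (b). Then Lemma~\ref{Lem:perturb}(1), with $w'=w(0)$, would contradict the minimality of $t_0$.
\end{proof}

\section{The Extremal Center}\label{sec:extremal}

In this section $d\geq1$. We first minimize the largest entry of $w$, and then the other one.

\begin{Def}
The \emph{slope} $\delta=\delta(A)\in[1,\infty]$ is the supremum of the rational numbers $\epsilon\geq1$ for which there is a permissible center of type $(1/\epsilon,\ldots,1/\epsilon)$.
\end{Def}

For $\epsilon>1$, condition \eqref{eq:P} for this type means that $\nu(y_i)\geq\epsilon\,\nu(\fm)$ for all $i$ and $\nu$. So this agrees with the definition in the introduction. By Lemma~\ref{Lem:val}, every permissible type satisfies $\max_jw_j\geq1/\delta$.

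\begin{Lem}\label{Lem:unique1}
There is at most one permissible center of type $(1/\epsilon,\ldots,1/\epsilon)$.
\end{Lem}

\begin{proof}
This is clear for $\epsilon=1$. Let $\epsilon>1$ and consider permissible presentations $(y;u)$ and $(y';u')$ of centers $v$ and $v'$ of this type. By Lemma~\ref{Lem:present}(1) it suffices to show that $v(y_i')\geq1$.

Otherwise $y_i'=g+g'$, where $g$ is a form of degree $j<\epsilon$ in $(u)$ with some unit coefficient, and $g'\in\langle y\rangle+M^{j+1}$. Then $\nu(g)\geq\min\{\epsilon,j+1\}\,\nu(\fm)$ for all $\nu\in\cV(A)$. By (F1), the class of $g$ in degree $j$ of $\gr_\fm(A)$ is nilpotent. But $k[U]$ injects into $\gr_\fm(A)$, by Lemma~\ref{Lem:mult}(1) for the type $(1,\ldots,1)$.
\end{proof}

\begin{Cor}\label{Cor:slope}
\begin{enumerate}
\item If $\delta<\infty$, then the supremum is attained, and $l\delta\in\IZ$ for some integer $1\leq l\leq n$.
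\item If $\epsilon<\delta$, the permissible center of type $(1/\epsilon,\ldots,1/\epsilon)$ has trivial cone.
\item A permissible center of type $w>0$ with $\max_jw_j=1/\delta$ has non-trivial cone.
\end{enumerate}
\end{Cor}

\begin{proof}
Part (1) follows from Lemma~\ref{Lem:threshold}. For (2), Lemma~\ref{Lem:unique1} allows us to use coordinates which are permissible for some $\epsilon'>\epsilon$. Then the $Y_i$ are nilpotent by Lemma~\ref{Lem:perturb}(2). If the cone in (3) were trivial, we could make the $Y_i$ nilpotent by a change of coordinates. Lemma~\ref{Lem:perturb}(1), with $w'=0$, would then lower all the $w_j$.
\end{proof}

Now let $d=2$, and let $v$ be permissible of type $(w_1,w_2)$ with $w_1\geq w_2>0$. A \emph{splitting} of its cone is a graded $k$-subalgebra $T\subset\gr_v(R)$ such that
\begin{itemize}
\item $\gr_v(R)=T[Z]$ is a polynomial ring over $T$ in one element of degree $w_2$,
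\item the ideal of $C_\red$ is generated by elements of $T$.
\end{itemize}
Then $C_\red=D\times\IA^1$ for a reduced curve $D\subset\Spec T$. The ring $T\cong\gr_v(R)/\langle Z\rangle$ has homogeneous coordinates $(Y,U_1)$, of degrees $(1,\ldots,1,w_1)$, such that $D$ is finite over $k[U_1]$. Indeed, if $w_1=1$, we take for $U_1$ a general linear form. If $w_1<1$, then $k[U_1,Z]$ is generated by the elements of degree less than $1$, so it equals $S$.

\begin{Lem}\label{Lem:split-lower}
Let $v$ be as above.
\begin{enumerate}
\item If $(y;u)$ presents $v$ and $(y;u;w_1,t)$ is permissible for some $t<w_2$, then $k[Y,U_1]$ is a splitting.
\item If there is a splitting, then there is a permissible center of type $(w_1,t)$ for some $t<w_2$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) By Lemma~\ref{Lem:perturb}(2), $C$ lies in the product of a curve in $\Spec k[Y,U_1]$ with the $U_2$-line. Having pure dimension two, $C_\red$ is a union of components of this product.

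(2) Lift the coordinates $(Y;U_1,Z)$ just described, and apply Lemma~\ref{Lem:perturb}(1) with $w'=(w_1,0)$.
\end{proof}

\begin{Lem}\label{Lem:split}
Suppose that the cone $C$ is non-trivial, and let $K/k$ be a separable field extension. Then $C_K$ has at most one splitting. If it has one, so has $C$.
\end{Lem}

\begin{proof}
The scheme $(C_\red)_K$ is reduced and singular at the vertex. So for the uniqueness we may write $k$ for $K$. Let $T$ and $T'$ be splittings. Their parts of degree $w_2$ are hyperplanes. If $Z$ lies in neither, then $\gr_v(R)=T[Z]=T'[Z]$, and both splittings give the curve $D=C_\red\cap V(Z)$.

Choose coordinates $(Y,U_1)$ of $T$ as above, and let $(Y',U_1')$ be the coordinates of $T'$ which are congruent to them modulo $Z$. For degree reasons,
\[
U_1'=U_1+cZ^j,\qquad Y'=Y+H(U_1,Z),
\]
with $c\in k$, $j\geq1$ and $H(U_1,0)=0$. Comparing the two descriptions of the slice $Z=a$ of $C_\red$, we see that for every $a\in k$ the automorphism
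\[
(Y,U_1)\longmapsto(Y+H(U_1,a),\ U_1+ca^j)
\]
preserves $D$. If $c\neq0$, the origin has infinitely many images. It is then a regular point of $D$, and $C$ is trivial. Hence $c=0$. For $b$ in an algebraic closure of $k$, the fiber of $D$ over $U_1=b$ is a non-empty finite set, stable under translation by all $H(b,a)$, $a\in k$. So $H(b,Z)$ is constant, hence zero. Thus $H=0$ and $T=T'$.

Now let $T$ be a splitting of $C_K$. The ring $K\otimes_kK$ is reduced, and its localizations at minimal primes are separable extensions of $k$. By uniqueness, the two pull-backs of $T$ agree over these fields. Each graded piece of $T$ is a point of a Grassmannian, so they agree over $K\otimes_kK$. Hence $T$ descends to $k$, and the descended algebra is a splitting.
\end{proof}

\begin{Prop}\label{Prop:unique2}
Let $d=2$, $\delta<\infty$ and $w_1:=1/\delta$. For $0<t\leq w_1$ there is at most one permissible center of type $(w_1,t)$.
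\end{Prop}

\begin{proof}
Let $(y;u)$ and $(y';u')$ be permissible for this type. For rational $\tau\in[t,w_1]$, they define permissible centers $v_\tau$ and $v'_\tau$ of type $(w_1,\tau)$. By Lemma~\ref{Lem:present}(1), $v_\tau=v_\tau'$ if and only if
\begin{equation}\label{eq:agree}
v_\tau(y'_i)\geq1\ \text{ for all }i,\qquad v_\tau(u_1')\geq w_1.
\end{equation}
These are finitely many rational linear inequalities in $\tau$, and they hold for $\tau=w_1$ by Lemma~\ref{Lem:unique1}. Let $\tau$ be their least solution in $[t,w_1]$, and suppose $\tau>t$.

The cone of $v_\tau$ is non-trivial by Corollary~\ref{Cor:slope}(3). Lemmas~\ref{Lem:split-lower}(1) and~\ref{Lem:split} give $k[Y,U_1]=k[Y',U_1']$. Thus the monomials of $y_i'$ and $u_1'$ which give equality in \eqref{eq:agree} do not involve $u_2$. So \eqref{eq:agree} holds for slightly smaller $\tau$, a contradiction.
\end{proof}

\begin{Def}\label{Def:extremal}
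Suppose $\delta<\infty$. If $d=1$, the \emph{extremal center} is the permissible center of type $(1/\delta)$. If $d=2$, let $w_2$ be the infimum of the $t$ for which there is a permissible center of type $(1/\delta,t)$. If $w_2>0$, the \emph{extremal center} is the permissible center of type $(1/\delta,w_2)$. In all other cases there is no extremal center.
\end{Def}

A positive infimum is attained, since the numbers $t_0$ allowed by Lemma~\ref{Lem:threshold} accumulate only at $0$.

We call $R\to R'$ a \emph{separable extension} if it is a regular local homomorphism of excellent regular local rings and $MR'$ is the maximal ideal of $R'$. The residue field extension $k'/k$ is then separable. The completion is an example. We write $A':=A\otimes_RR'$.

\begin{Prop}\label{Prop:sep}
For a separable extension, $\delta(A')=\delta(A)$. If $A$ has an extremal center, its pull-back is the extremal center of $A'$.
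\end{Prop}

\begin{proof}
A permissible center of type $w>0$ pulls back to a permissible center with cone $C_{k'}$. So $\delta(A')\geq\delta(A)$. A non-trivial cone stays non-trivial over $k'$, so equality follows from Corollary~\ref{Cor:slope}. This also settles the case $d=1$.

If $d=2$, the cone of the extremal center has no splitting, by Lemma~\ref{Lem:split-lower}(2). By Lemma~\ref{Lem:split}, neither has $C_{k'}$. By Proposition~\ref{Prop:unique2} and Lemma~\ref{Lem:split-lower}(1), no smaller second weight is possible over $R'$.
\end{proof}

If there is no extremal center, the minimization converges in the completion.

\begin{Lem}\label{Lem:limit}
Suppose that $A$ has no extremal center. Then $\widehat A$ has a permissible center of type $0$ if $\delta=\infty$, and of type $(1/\delta,0)$ if $\delta<\infty$.
\end{Lem}

\begin{proof}
Put $w(t):=(t,\ldots,t)$ in the first case and $w(t):=(1/\delta,t)$ in the second. For small rational $t>0$ there is a unique permissible center $v_t$ of type $w(t)$. In a presentation, let $(z)$ be the coordinates of weight $t$. Let $(x)$ be the others, and let $a_i$ be their weights, which do not depend on $t$. Choose $c\in(0,1)$ such that a monomial in $(x)$ of weight less than $a_i$ has weight at most $a_i-c$. Choose small rational numbers $c>t_1>t_2>\cdots$ tending to $0$.

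Suppose that $(x^{(m)};z)$ presents $v_{t_m}$. Take a permissible presentation $(x';z')$ of $v_{t_{m+1}}$. By uniqueness it also presents $v_{t_m}$, so $v_{t_m}\geq v_{t_{m+1}}$. Expand $x_i^{(m)}$ in $(x';z')$, and let $x_i^{(m+1)}$ be the sum of the terms whose $x'$-part has weight at least $a_i$. The other terms lie in $M^{\lceil c/t_m\rceil}\subset M^2$. By Lemma~\ref{Lem:present}(1), $(x^{(m+1)};z)$ presents $v_{t_{m+1}}$. The $x^{(m)}$ converge to a system $\widehat x$, and $(\widehat x;z)$ presents the pull-back to $\widehat R$ of every $v_{t_m}$.

If $\delta>1$, these presentations are permissible by Remark~\ref{Rk:perm}, and we conclude by letting $t_m$ tend to $0$ in Lemma~\ref{Lem:val}.

If $\delta=1$, we still have to choose $u_1$ among the linear combinations of the $r+1$ elements $\widehat x_i$. Fix $nr+1$ linear forms over $k$, any $r+1$ of which are independent. The section $Z=0$ of the cone of $v_{t_m}$ is a curve with at most $n$ components, by \eqref{eq:proj}. At most $r$ of the forms vanish on each component. So some form vanishes on no component, and a lift of it can serve as $u_1$. One of the forms does so for infinitely many $m$, and we conclude as before.
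\end{proof}

\section{Ordinary Points: Descent from the Completion}\label{sec:ordinary}

\begin{Def}\label{Def:final}
A permissible center of type $w$ is \emph{final} if at most one $w_j$ is positive and $e(\cO_{C,Q})<n$ for every $Q\in C$ outside the vertex. The ring $A$ is \emph{ordinary} if it has a final center, and \emph{special} otherwise.
\end{Def}

The locus of multiplicity $n$ in $C$ is closed and $\Gm$-stable. By properness, it therefore suffices to test homogeneous primes $Q$ lying over $M$. By (F3), final centers pull back to final centers along regular local homomorphisms. We have two basic cases:
\begin{itemize}
\item A permissible center of type $0$ is final, since $C$ is supported on the vertex. In particular, $A$ is ordinary if $d=0$.
\item If $d=1$, a permissible center of type $w_1>0$ is final if and only if it is extremal. Indeed, by \eqref{eq:proj} and Lemma~\ref{Lem:trivial}, $C$ has multiplicity $n$ at a generic point if and only if it is trivial. Now apply Corollary~\ref{Cor:slope}.
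\end{itemize}

\begin{Lem}\label{Lem:final}
The support of a final center is the set $\Sigma$ of points of multiplicity $n$ in $\Spec A$. There is at most one final center.
\end{Lem}

\begin{proof}
We have $V(\fp)\subset\Sigma$ by Lemma~\ref{Lem:mult}(1) and (F3). The points of $B_A\cap B_+$ of multiplicity at least $n$ form a closed $\Gm$-stable set. Its image in $\Spec A$ is closed, and it misses the closed point by Lemma~\ref{Lem:mult}(3). So it is empty, which gives $\Sigma\subset V(\fp)$.

Thus $\fp$ is determined by $A$. If it has height $r$, the center is the $\fp$-adic one. Otherwise, the localization of the center at $\fp$ is final of positive type for the one-dimensional ring $A_\fp$. Hence it is the extremal center of $A_\fp$. This determines the valuation.
\end{proof}

The first step of the next proof is the argument of \cite[Proposition~4.1]{CS21}, with the multiplicity in place of the Hilbert--Samuel function.

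\begin{Prop}\label{Prop:descent}
Let $R\to R'$ be a separable extension. Then $A$ is ordinary if and only if $A'$ is ordinary.
\end{Prop}

\begin{proof}
Let $\cF'$ be a final center of $A'$, with support $\fp'$. Let $\fp\subset R$ be the radical ideal of $\Sigma$. Since $R\to R'$ is regular, $\fp R'$ is radical and defines the locus of multiplicity $n$ in $\Spec A'$. By Lemma~\ref{Lem:final}, $\fp R'=\fp'$. In particular, $\fp$ is prime.

We claim that the ideals $\cF'^\lambda$ are extended from $R$. For type $0$ they are powers of $\fp'$, and this is clear. Otherwise $\cF'$ localizes to the extremal center of $A'_{\fp'}$. The map $R_\fp\to R'_{\fp'}$ is a separable extension. By Proposition~\ref{Prop:sep}, $A_\fp$ has finite slope, and its extremal center pulls back to that of $A'_{\fp'}$. Let $\cF^\lambda\subset R$ be the contractions of its ideals. For $\lambda>0$ they are $\fp$-primary. As $R'$ is flat over $R$ and $\fp R'$ is prime, $\cF^\lambda R'$ is $\fp'$-primary. It agrees with $\cF'^\lambda$ at $\fp'$, so the two are equal. This proves the claim.

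By Lemma~\ref{Lem:present}(2), $\cF'$ is the pull-back of a center on $R$. This center is permissible by Remark~\ref{Rk:perm}. It is final by (F3), since the morphism between the cones is regular and surjective.
\end{proof}

\begin{Thm}\label{Thm:special}
If $A$ is special, then $d=2$, $\delta(A)<\infty$, and $A$ has an extremal center.
\end{Thm}

\begin{proof}
In view of the two basic cases, it suffices to show that $A$ is ordinary if $d\geq1$ and there is no extremal center. By Proposition~\ref{Prop:descent}, it is enough to prove that the center of Lemma~\ref{Lem:limit} is final. We may assume that it has type $(1/\delta,0)$. Let $(y;u_1,u_2)$ be a permissible presentation in $\widehat R$.

Suppose that a homogeneous prime $Q$ over the closed point, outside the vertex, has multiplicity $n$. It lies over $u_2S$. By Lemma~\ref{Lem:mult}(3), the reduced fiber $(C\cap V(u_2))_\red$ is finite and birational over $\Spec k[U_1]$. So it is given by homogeneous equations $Y_i=H_i(U_1)$, and after changing $(y)$ we may assume $H_i=0$. Hence there are $f_i\in J\widehat R$ whose initial forms are congruent to $Y_i^m$ modulo $u_2$, for some $m$.

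Now give $u_2$ the weight $1/\delta$. The new center is permissible, and the new initial form of $f_i$ is $Y_i^m$. So its cone is trivial. This contradicts Corollary~\ref{Cor:slope}(3), because $\delta(\widehat A)=\delta$.
\end{proof}

\begin{Lem}\label{Lem:open}
Let $X$ be a closed subscheme of pure codimension $r$ of an excellent regular scheme. Let $x\in X$ be a point which satisfies Hypothesis~\ref{Hyp} and is ordinary of multiplicity $n$. Then, in a neighborhood of $x$, every point of multiplicity $n$ which satisfies Hypothesis~\ref{Hyp} is ordinary.
\end{Lem}

\begin{proof}
Extend to a neighborhood the coordinates of positive weight of the final center, together with the equations of integral dependence expressing \eqref{eq:P}. By excellence and Lemma~\ref{Lem:final}, we may assume that these coordinates define a regular irreducible subscheme $Z$, equal to the locus of multiplicity $n$. They then define a permissible center at each point of $Z$. The points of the cone outside the vertex with multiplicity at least $n$ have closed image in $Z$. This image does not contain $x$, and we remove it.
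\end{proof}

\section{Special Points: Decrease of the Slope}\label{sec:special}

The next lemma is the only place where the characteristic has to be discussed.

\begin{Lem}\label{Lem:roots}
Let $k$ be an infinite field, and let $S=k[U_1,U_2]$ be graded by rational degrees $1\geq w_1\geq w_2>0$. Put $\delta:=1/w_1$. Let $\pi\in S$ be homogeneous and irreducible, and extend the $\pi$-adic valuation to a valuation $\nu_\pi$ of an algebraic closure of the fraction field of $S$. Let $F\in S[Y]$ be monic and homogeneous, where $\deg Y=1$. Suppose that there is $h\in S_{\langle\pi\rangle}$ with
\begin{equation}\label{eq:close}
\nu_\pi(\alpha-h)\geq\delta\qquad\text{for every root $\alpha$ of $F$.}
\end{equation}
\begin{enumerate}
\item If $\deg\pi>w_1$, then $F=(Y-H)^m$, with $H\in S$ homogeneous of degree $1$.
\item If $\deg\pi\leq w_1$, then $S=k[\pi,Z]$ for a homogeneous $Z$, and \eqref{eq:close} holds with $h$ replaced by some $H\in S$, homogeneous of degree $1$.
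\end{enumerate}
\end{Lem}

\begin{proof}
Up to a scalar, either $\pi=U_2$ or $\pi$ contains a monomial $U_1^a$. So $\deg\pi\geq2w_1$ in case (1), while $\pi=U_2$ or $\pi=U_1+cU_2^j$ in case (2).

(1) Let $\alpha_1,\ldots,\alpha_m$ be the roots, with repetitions. The $l$-th elementary symmetric function of the differences $\alpha_i-\alpha_j$ is an element of $S$ of degree $l$, with value at least $l\delta$. Since $\delta\deg\pi>1$, it is zero. So $F$ has a single root $\alpha$, and $F$ is a power of an irreducible polynomial $Y^q-G$, with $G\in S$ homogeneous of degree $q$. We have to show that $q=1$.

Otherwise $k$ has characteristic $p>0$, $q$ is a power of $p$, and $G$ is not a $p$-th power. Consider the derivations $\partial/\partial U_1$ and $\partial/\partial U_2$, and the derivations of $k$ acting on the coefficients. Their common kernel is $S^p$. Let $D$ be any of them with $DG\neq0$. We have $\nu_\pi(G-h^q)\geq q\delta$ and $D(h^q)=0$, so $\nu_\pi(DG)\geq q\delta-1$. Therefore
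\[
q\ \geq\ \deg DG\ \geq\ (q\delta-1)\deg\pi\ \geq\ (q\delta-1)\cdot2w_1\ =\ 2q-2w_1.
\]
This forces $q=p=2$, $w_1=1$ and $\deg DG=\deg\pi=2$. In particular, $D$ is not a partial derivative. So $G\in k[U_1^2,U_2^2]$, and $\pi$ is proportional to $DG$. We may thus write $\pi=U_1^2+cV^2$, where $V$ is a power of $U_2$ of degree $1$ and $c\notin k^2$.

The residue field at $\pi$ is $k(\sqrt c)(U_2)$, with $U_1=\sqrt c\,V$. In this field $h^2=G=\gamma V^2$ for some $\gamma\in k$. So $\gamma$ is a square in $k(\sqrt c)$, and $h$ has the same residue as $H:=aV+bU_1$, for suitable $a,b\in k$. Then
\[
G-H^2=(G-h^2)+(h-H)^2
\]
has degree $2$ and is divisible by $\pi^2$, which has degree $4$. Hence $G=H^2$, a contradiction.

(2) Write $S=k[\pi,Z]$, with $Z$ one of the variables. There is an element
\[
H=\sum_{0\leq j<\delta}h_j\pi^j,\qquad h_j\in k(Z),
\]
with $\nu_\pi(H-h)\geq\delta$. It is the only element of this shape which satisfies \eqref{eq:close}. That condition says that the coefficient of $Y^{m-l}$ in $F(Y+H)$ has $\pi$-adic order at least $l\delta$, for all $l$, where $m=\deg F$. So it is compatible with the action of $k^\times$ given by the grading, after clearing denominators. As $k$ is infinite, uniqueness implies that $H$ is homogeneous of degree $1$. Hence $h_j$ is zero or a monomial of degree $1-j\deg\pi$. This degree is positive, because $j<\delta$ and $\deg\pi\leq1/\delta$. So $H\in S$.
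\end{proof}

\begin{Thm}\label{Thm:drop}
Let $d=2$ and let $v$ be the extremal center of $A$. Let $Q\in C$ be a homogeneous prime other than the vertex, and put $A_1:=\cO_{B_A,Q}$. Then either $e(A_1)<n$, or $e(A_1)=n$ and $\delta(A_1)<\delta(A)$.
\end{Thm}

\begin{proof}
Fix a permissible presentation of $v$, of type $(w_1,w_2)$, with $w_1=1/\delta$. By Lemma~\ref{Lem:mult}(3), $e(A_1)\leq n$. Assume that $e(A_1)=n$ and $\delta(A_1)\geq\delta$. We shall lower the weights of $v$.

By Lemma~\ref{Lem:mult}(3), $Q$ is the only point of $C$ over $\fq:=Q\cap S$, and $\kappa(Q)=\kappa(\fq)$. The cone is non-trivial, so $\fq\neq0$. Hence $\fq=\langle\pi\rangle$, with $\pi$ homogeneous and irreducible. Put $R_1:=\cO_{B,Q}$, so that $R_1/\langle s\rangle=S[Y]_Q$ and $A_1/\langle s\rangle=\cO_{C,Q}$. Let $\widetilde\pi\in R_1$ be a lift of $\pi$. Then
\[
e(\langle\widetilde\pi,s\rangle A_1)=e(\pi\,\cO_{C,Q})=n.
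\]
By (F2), $\widetilde\pi$ and $s$ generate a reduction of the maximal ideal of $A_1$. So $\pi$ generates a reduction of the maximal ideal of $\cO_{C,Q}$.

\smallskip
\noindent\emph{Step 1. There are $h_i\in S_\fq$ such that}
\begin{equation}\label{eq:step1}
\nu(Y_i-h_i)\geq\delta\,\nu(\pi)\qquad\text{for all }\nu\in\cV(\cO_{C,Q}).
\end{equation}
If $\delta=1$, it suffices to choose $h_i$ with the same residue as $Y_i$.

Let $\delta>1$. Since $\delta(A_1)\geq\delta$, there is a permissible presentation in $R_1$ of type $(1/\delta,1/\delta)$. Let $(z)=(z_1,\ldots,z_r)$ be its coordinates of weight $1$. The reduced tangent cone of $A_1$ is the plane defined by their initial forms. The linear parts of $\widetilde\pi$ and $s$ cut out the origin in this plane. So $(z,\widetilde\pi,s)$ is a regular system of parameters of $R_1$. Consequently $R_1/\langle z,s\rangle$ is a discrete valuation ring over $S_\fq$, with uniformizer $\pi$ and residue field $\kappa(\fq)$. We can therefore choose $h_i\in S_\fq$ such that
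\[
Y_i-h_i\in\langle z,\pi^{\lceil\delta\rceil}\rangle\subset S[Y]_Q.
\]
For sufficiently divisible $N$, each $z_j^N$ is integral over $\langle\widetilde\pi,s\rangle^{N\delta}A_1$, hence over $\pi^{N\delta}\cO_{C,Q}$. This gives \eqref{eq:step1}.

\smallskip
\noindent\emph{Step 2. Passing to polynomials.}
Let $F_i\in S[Y_i]$ be the product of the minimal polynomials of $Y_i$ on the components of $C$. A root of $F_i$ is the image of $Y_i$ under an $S$-embedding of the function field of a component into the algebraic closure. The pull-back of $\nu_\pi$ under this embedding is centered at a point of $C$ over $\fq$, that is, at $Q$. So \eqref{eq:step1} shows that $F_i$ and $h_i$ satisfy \eqref{eq:close}.

If $\deg\pi>w_1$, Lemma~\ref{Lem:roots}(1) implies that $C$ is trivial, which it is not. So Lemma~\ref{Lem:roots}(2) applies, and $S=k[\pi,Z]$. After replacing each $Y_i$ by $Y_i-H_i$, the coefficient of $Y_i^{\deg F_i-l}$ in $F_i$ is divisible by $\pi^{\lceil l\delta\rceil}$, for all $l$.

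\smallskip
\noindent\emph{Step 3. Lowering the weights.}
Lift $(Y;\pi,Z)$ to a presentation of $v$. It is permissible, of type $(\deg\pi,\deg Z)$. By Step~2, Lemma~\ref{Lem:perturb}(1) applies with $w'=(w_1,0)$. So there is a permissible center of type
\[
\big((1-\varepsilon)\deg\pi+\varepsilon w_1,\ (1-\varepsilon)\deg Z\big)
\]
for some $0<\varepsilon<1$. If $\deg\pi=w_1$, this type is $(w_1,(1-\varepsilon)w_2)$, contrary to the minimality of $w_2$. If $\deg\pi<w_1$, both entries are less than $w_1=1/\delta$, contrary to the definition of $\delta$.
\end{proof}

\section{Global Construction I: Surfaces}\label{sec:globalI}

We prove Theorem~\ref{Main:A}. Replacing a smooth cover $U$ by $\IA^1_U$, we may assume that all local rings of $\cW$ under consideration have infinite residue fields. Then Hypothesis~\ref{Hyp} holds at every point of $\cX$.

\begin{Obs}\label{Obs:charts}
Let $\cW_1\to\cW$ be a morphism sending $\xi_1$ to $\xi$, and let $x\in U$ be a generic point of the fiber over $\xi$. A smooth cover of $U\times_\cW\cW_1$ has a point lying over both $x$ and $\xi_1$. Any generization of this point within the fiber over $\xi_1$ still lies over $x$. So some generic point of the fiber over $\xi_1$ lies over $x$.

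In the same way, let $x\in U$ and $x'\in U'$ be generic points of the fibers over $\xi$. A smooth cover of $U\times_\cW U'$ has a point over $x$ and $x'$ which is generic in the fiber over $\xi$. This point is then generic in the fibers over $x$ and over $x'$. Hence any two local rings of $\cW$ at $\xi$ have a common separable extension.
\end{Obs}

\begin{proof}[Proof of Theorem~\ref{Main:A}]
Let $A$ be a local ring of $\cX$ at $\xi$. Put $\iota_\cX(\xi):=(e(A),0)$ if $A$ is ordinary, and $\iota_\cX(\xi):=(e(A),\delta(A))$ if $A$ is special. This lies in $\Gamma$ by Theorem~\ref{Thm:special} and Corollary~\ref{Cor:slope}(1). It is independent of the choice of $A$ by Observation~\ref{Obs:charts} and Propositions~\ref{Prop:sep} and~\ref{Prop:descent}. By \emph{the center of $A$} we mean the final center if $A$ is ordinary, and the extremal center if $A$ is special. It is compatible with separable extensions.

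\smallskip
\noindent\emph{Proof of (1).}
At a regular point, the ideal $J$ itself defines a final center of type $0$. Together with (F3), this gives the statement on the value $(1,0)$.

The multiplicity is upper semicontinuous. Fix $n$, remove the points of larger multiplicity, and let $\Sigma\subset|\cX|$ be the closed set of points of multiplicity $n$. The map $|U|\to|\cW|$ is open, and an open set meeting a fiber contains a generic point of that fiber. So, by Lemma~\ref{Lem:open}, the special points form a closed subset of $\Sigma$.

Let $\eta\in|\cX|$ be a proper generization of $\xi$. Then some local ring of $\cX$ at $\eta$ is the localization of a local ring at $\xi$ at a non-maximal prime. It has dimension at most one, so $\eta$ is ordinary by Theorem~\ref{Thm:special}. Since $|\cX|$ is a Noetherian sober space, the special points of $\Sigma$ are therefore finitely many closed points. This proves the upper semicontinuity of $\iota_\cX$.

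\smallskip
\noindent\emph{Proof of (2).}
Let $n$ be the maximal multiplicity and $Z$ the maximal locus of $\iota_\cX$. Either $Z$ is a finite set of closed special points, or $Z=\Sigma$ and all its points are ordinary. Each generic point $\eta$ of the preimage $Z_U\subset U$ is generic in its fiber. Let $v_\eta$ be the center of the local ring at $\eta$. For $\lambda>0$, let $\cF^\lambda\subset\cO_U$ be the intersection, over all $\eta$, of the primary ideals defined by $v_\eta\geq\lambda$.

The pull-back of an ideal without embedded components under a regular morphism has no embedded components. So compatibility of $\cF$ with smooth morphisms of covers can be checked at the generic points, where we know it. Hence $\cF$ descends to a family $\cF_\cX$ of ideals on $\cW$, with support $Z$.

Let $x\in Z_U$ be generic in its fiber. Then the stalk $\cF_x$ is the center of the local ring at $x$. For special points this is the definition. For ordinary points it holds because the final center has support $\Sigma$, has primary ideals, and localizes to the final center at the generic point of its support. Now let $x'$ be any point in the same fiber as $x$. Choose a point over $x$ and $x'$ in a smooth cover of $U\times_\cW U$. There the pull-back of $\cF$ is a center, so $\cF_{x'}$ is a center by Lemma~\ref{Lem:present}(2). A presentation of $\cF_{x'}$ defines $\cF$ on a neighborhood, since both families consist of the primary ideals of the same valuation. Thus $\cF_\cX$ is a center.

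\smallskip
\noindent\emph{Proof of (3).}
The stack $\cW'$ is regular, and $\cX'$ is reduced of pure codimension $r$. Nothing changes outside $Z$. Let $\xi'\in|\cX'|$ lie over $\xi\in Z$, and let $A$ be a local ring at $\xi$. By Observation~\ref{Obs:charts}, some local ring of $\cX'$ at $\xi'$ has the form $A_1=\cO_{B_A,Q}$, where $Q\in C$ lies over $M$ and outside the vertex. The largest homogeneous prime contained in $Q$ has the same image in $[B_+/\Gm]$. As $Q$ is generic in its fiber, $Q$ is homogeneous.

It follows that $Q$ is properly contained in the homogeneous maximal ideal of $\gr_v(A)$, which has height $d$. So
\begin{equation}\label{eq:dim}
\dim A_1=\dim\cO_{C,Q}+1\leq d.
\end{equation}
Thus $\cX'$ has dimension at most two. If $A$ is ordinary, then $e(A_1)\leq e(\cO_{C,Q})<n$. If $A$ is special, Theorem~\ref{Thm:drop} gives $e(A_1)<n$ or
\[
\iota_{\cX'}(\xi')\leq(n,\delta(A_1))<(n,\delta(A)).
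\]
In all cases $\iota_{\cX'}(\xi')<\iota_\cX(\xi)$.

\smallskip
\noindent\emph{Proof of (4).}
Let $\phi(\xi_1)=\xi$. Observation~\ref{Obs:charts} provides local rings $R$ at $\xi$ and $R'$ at $\xi_1$, and a regular local homomorphism $R\to R'$. If $A$ is ordinary, its final center pulls back to a final center of $A'$. If $A$ is special, then $\dim A=2\geq\dim A'$. So the closed fiber of $R\to R'$ is regular of dimension zero, and $R\to R'$ is a separable extension. In both cases the invariants agree and the center pulls back to the center. If $\phi$ is surjective, the maxima agree. The two global centers then coincide at the generic points of their common support, hence everywhere.

\smallskip
The last assertion of the theorem holds because $\Gamma$ is well-ordered.
\end{proof}

\begin{Rk}
Suppose $\max\iota_\cX=(n,\delta)$ with $n\geq2$. By Corollary~\ref{Cor:slope}(1), the slopes occurring in multiplicity $n$ are fractions with denominator at most $n$. So the maximal multiplicity drops after at most $1+n(n+1)\delta/2$ blow-ups.
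\end{Rk}

\section{Global Construction II: Ideals}\label{sec:globalII}

We deduce Theorem~\ref{Main:B} by replacing the ideal locally by a hypersurface. This is why we allowed non-reduced rings in Hypothesis~\ref{Hyp}. For a general reduction of principalization to hypersurfaces in the setting of ordinary blow-ups, see \cite{CPS}.

\begin{proof}[Proof of Theorem~\ref{Main:B}]
Let $R$ be a local ring of $\cW$ with infinite residue field, in which the stalk $I$ of $\cI$ has order $b\geq1$. Choose generators $f_1,\ldots,f_m$ of $I$ which all have order $b$. Put $f:=f_1\cdots f_m$ and $A:=R/\langle f\rangle$. Then Hypothesis~\ref{Hyp} holds, with $r=1$ and $n=mb$.

Let $v$ be a center with weights in $[0,1]$. Then $v\leq\ord_M$. For non-zero $g\in M$, equality $v(g)=\ord_M(g)$ holds if and only if $\ini_v(g)$ contains, with a unit coefficient, a monomial in the variables of weight $1$. By Remark~\ref{Rk:perm}, this means that $v$ is permissible for $R/\langle g\rangle$. Consequently,
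\begin{equation}\label{eq:ideal}
v\text{ is permissible for }A\iff v(f_j)=b\text{ for all }j\iff v(I)=b.
\end{equation}
So the permissible centers, the slope and the extremal center depend only on $I$. For fixed coordinates, \eqref{eq:ideal} shows that the best $\epsilon$ in the definition of the slope is the minimum of $|E|/(b-i)$ over the monomials $y^iu^E$ with $i<b$ occurring in the $f_j$. Hence $b!\,\delta\in\IZ$ if $\delta$ is finite.

Let $v$ be permissible. The weak transform $I':=s^{-\ell b}I\cO_B$ is generated by the elements $f_j':=s^{-\ell b}f_j$, and their product defines $B_A$. Let $Q$ be a point of the divisor $s=0$. By Lemma~\ref{Lem:mult}(3), applied to $R/\langle f_j\rangle$, both $f_j'$ and $\ini_v(f_j)$ have order at most $b$ at $Q$. This has two consequences.
\begin{itemize}
\item The cone $C$ has multiplicity $mb$ at $Q$ if and only if the restriction of $I'$ to $s=0$ has order $b$ at $Q$. So being final depends only on $I$.
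\item The order of $I'$ at $Q$ is at most $b$, with equality if and only if $B_A$ has multiplicity $mb$ at $Q$. In that case the $f_j'$ are again generators of order $b$.
\end{itemize}
Likewise, on a neighborhood of the given point in a smooth cover, all $f_j$ have order at most $b$. There the locus where $\cI$ has order $b$ is the locus where $f$ has order $mb$, and at each of its points the $f_j$ are generators of order $b$.

Put $\iota_\cI:=(b,0)$ if $A$ is ordinary, $\iota_\cI:=(b,\delta(A))$ if $A$ is special, and $\iota_\cI:=(0,0)$ outside $V(\cI)$. By the above, the results of sections~\ref{sec:extremal} to~\ref{sec:special} hold for $I$, with the order in place of the multiplicity and the weak transform in place of the strict transform. The arguments of section~\ref{sec:globalI} for semicontinuity, gluing, decrease and functoriality now apply without change. The blow-up has dimension at most three, by the argument for \eqref{eq:dim} applied to $\gr_v(R)$.

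The process stops when the maximum is $(0,0)$, that is, when the weak transform is the unit ideal. The pull-back of $\cI$ is then a product of powers of the pull-backs of the exceptional ideals, so it is invertible.
\end{proof}

\section{On Higher Dimension and Some Examples}\label{sec:examples}

We begin with the surfaces discussed in \cite{AT}.

\begin{Ex}
In characteristic two, consider $y^2+u_1^2u_2$ and $y^2+u_1^2u_2+yu_1u_2^m$, for $m\geq1$. The center of type $(1,0)$ is permissible, and its cone is given by the same equation, with $Y,U_1$ in place of $y,u_1$. This cone is regular outside the vertex. So $\iota=(2,0)$ along the whole singular line, and one blow-up resolves the surface.
\end{Ex}

The same equation also occurs as the cone of an isolated singularity, where there is no line to blow up. Here the generic points of orbits are essential.

\begin{Ex}
Let $k$ be algebraically closed of characteristic two, and let
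\[
f=y^2+u_1^2u_2+yu_2^m,\qquad m\geq3.
\]
The origin is an isolated singular point, hence special. The cone of type $(2/3,2/3)$ is $Y^2+U_1^2U_2=0$. It is non-trivial and has no splitting. So this center is extremal, and $\iota=(2,3/2)$. The strict transform in $B_+$ is defined by
\[
f'=y'^2+u_1'^2u_2'+s^{2m-3}y'u_2'^m.
\]
Its singular locus is the orbit $y'=u_1'=s=0$. At the closed point $u_2'=1$ of this orbit, with $z:=u_2'-1$, we have $f'\equiv(y'+u_1')^2+u_1'^2z$ modulo terms of order four, so no progress is visible. At the generic point of the orbit, $u_2'$ is a unit whose residue is not a square. The slope there is $1$, and $\iota=(2,1)$. By Theorem~\ref{Thm:drop}, a second blow-up resolves the surface, whatever the value of $m$.
\end{Ex}

Finally, we show that Theorem~\ref{Thm:drop} does not extend to threefolds.

\begin{Ex}\label{Ex:dim3}
Let $k$ be a field of characteristic $p>0$, let $\lambda\in k\setminus k^p$, and let $N>p$. At the origin of $\IA^4_k$, consider
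\[
f=y^p+\lambda u_1^p+u_2\pi^N,\qquad\pi:=u_2^p-\lambda u_3^p.
\]
The multiplicity is $p$. The initial form is not a power of a linear form over $k$, so the slope is $1$.

We claim that the lexicographically smallest permissible type is $(1,t,t)$, where $t:=p/(pN+1)$. Indeed, the linear parts of the coordinates of weight $1$ must span a space containing $y$ and $u_1$. Suppose that there are only two such coordinates, and restrict $f$ to the regular surface which they define. There $u_2,u_3$ are coordinates, and $y^p+\lambda u_1^p$ is a series in $u_2^p,u_3^p$. So the restriction has order at most $pN+1$, and its part of degree $pN+1$ is $u_2\pi^N$. This is not a power of a linear form, and the claim follows.

The polynomial $f$ is homogeneous for these weights, so its strict transform has the same equation; we omit the primes. At the homogeneous prime $\langle s,y,u_1,\pi\rangle$ we have $\lambda=(u_2^p-\pi)/u_3^p$, and hence
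\[
f=\Big(y+\frac{u_1u_2}{u_3}\Big)^p-\frac{\pi u_1^p}{u_3^p}+u_2\pi^N.
\]
The multiplicity is still $p$, and the slope is at least $1+1/p$. So the slope has increased. The cause is that $\lambda$ becomes a $p$-th power in the new residue field. An invariant for threefolds would have to take such extensions into account.
\end{Ex}

\end{document}
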